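# Rotation fixed points of braid varieties over the integers, and Gepner's conjecture on fusion rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mizuno identified the rotation fixed points on the braid variety of a power of a twisted Coxeter element with the spectrum of a fusion algebra, over a field of characteristic zero. We prove this over $\mathbb Z$, for every affine type and every level, and give explicit equations for the fixed locus. It follows that the integral fusion ideal in rank $r$ is generated by $r$ elements, as Gepner conjectured. The same equations prove the Kirillov–Kuniba–Nakanishi–Suzuki conjecture on quantum dimensions in all untwisted types. We also compute the eigenvalues of the rotation at the positive fixed point.

## 1. Introduction

### 1.1 Setting

We follow the notation of [M26]. Let $G$ be a pinned, split, simply connected semisimple group scheme over $\mathbb Z$. Its Dynkin diagram $\mathcal D$ is connected, with vertex set $I$. Write $T\subset B$, $U$, $U^-$, $W$, $P$, $\Phi$, $\alpha_i$, $\omega_i$ for the usual data.

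Let $\theta$ be a pinned automorphism of order $d$, and let $Z^\theta$ be the $\theta$-fixed subgroup scheme of the centre. Choose one vertex in each $\theta$-orbit and call these vertices $1,\dots,r$, in any order. Put $c=s_1\cdots s_r$. Let $\beta=c\,\theta(c)\cdots\theta^{d-1}(c)$ as a positive braid, and let $\Delta$ be the positive braid of $w_0$. For a level $\ell\ge0$ put
$$H=\operatorname{ord}(c\theta)=dh^\vee,\qquad L=d\ell,\qquad N=L+H .$$
Let $d_i$ be the size of the $\theta$-orbit of $i\in I$, and let $t_i=d/d_i$.

The affine diagram $\mathsf A=\operatorname{Aff}_\theta(\mathcal D^\vee)^\vee$ has dual Coxeter number $h^\vee$, and every affine type arises in this way [M26, Table 1]. The finite part of $\mathsf A$ has a root system $\Psi$ with weight lattice $P^\theta$ and Weyl group $W^\theta$. Its fundamental weights are $\varpi_i=\sum_{j\in\langle\theta\rangle i}\omega_j$. Its character ring
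$$\Lambda=\mathbb Z[P^\theta]^{W^\theta}=\mathbb Z[\chi_{\varpi_1},\dots,\chi_{\varpi_r}]$$
has the Weyl characters $\chi_\mu$ as a basis.

Let $M$ be the translation lattice of the affine Weyl group. Let $\mathcal T_\ell$ be the finite set of homomorphisms $P^\theta\to\mathbb C^\times$ that are trivial on $(\ell+h^\vee)M$ and nontrivial on every root of $\Psi$. The *fusion ideal* $J_\ell\subset\Lambda$ consists of the elements vanishing on $\mathcal T_\ell$, and the *fusion ring* is $R_\ell=\Lambda/J_\ell$.

By Weyl's formula, each $\chi_\mu$ restricts on $\mathcal T_\ell$ to $0$ or to $\pm\chi_\nu$, with $\nu$ in the set $P_\ell$ of dominant weights of level $\ell$. So $R_\ell$ is the ring of [Ho] and [M26, Definition 4.2].

### 1.2 Previous results

**Fixed points.** The main theorem of [M26] states that, over a field $K$ of characteristic zero,
$$[X(\beta^\ell\Delta)/T]^{\mathrm{rot}}\simeq \mathrm BZ^\theta\times\operatorname{Spec}(R_\ell\otimes K).$$
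Its proof shows that both sides are reduced and compares their points. This does not determine the ring $R_\ell$, and the method fails in positive characteristic. For example, for $\mathrm{SL}_2$ with $\ell+2=p$ an odd prime,
$$R_\ell\otimes\mathbb F_p=\mathbb F_p[x]/\bigl((x^2-4)^{(p-1)/2}\bigr).$$

**Generators of the fusion ideal.** Gepner [Ge] conjectured that the fusion ring is a global complete intersection, meaning that $J_\ell$ is generated by $r$ elements; see [Do, §1] and [An, §1] for this formulation. Among untwisted types, this was known over $\mathbb Z$ in types $A$ and $C$ [Ge, BMRS, GS, BR] and in rank two [An]. To my knowledge it was open at general level in all the others. Douglas [Do] found generating sets whose size is bounded independently of the level. They have about $2r$ elements for spin groups, and more than twenty for $F_4$ and $E_6$.

**Quantum dimensions.** Kirillov and Kuniba–Nakanishi–Suzuki conjectured that the quantum dimensions of Kirillov–Reshetikhin modules give a positive solution of the level restricted $Q$-system [KNS, Conjecture 14.2]. Lee [Le] proved this in classical types. Gleitz [Gl] proved it for $E_6$, with partial results for $E_7$ and $E_8$.

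### 1.3 New results

**Theorem A.** *For all $G,\theta,c$ and all $\ell\ge0$ there is an equivalence of fppf stacks over $\mathbb Z$*
$$[X(\beta^\ell\Delta)/T]^{\mathrm{rot}}\simeq \mathrm BZ^\theta\times\operatorname{Spec}R_\ell .$$
*Under it, $\chi_\mu$ is the twining character of the Weyl module $V_\mu$.*

By base change, Mizuno's theorem therefore holds over every base scheme, with its nilpotent structure.

In §4 we define explicit elements $Q_{i,m}\in\Lambda$, for $i\in I$ and $m\ge0$, as principal minors of powers of a Steinberg companion matrix. They satisfy $Q_{\theta(i),m}=Q_{i,m}$. Put
$$f_i=Q_{i,\,t_i\ell+1}\quad(1\le i\le r),\qquad q=\prod_{i\in I}Q_{i,\,t_i\ell}.$$

**Theorem B.** *For every affine type, twisted or untwisted, and every $\ell\ge0$:*

1. *We have $R_\ell=\Lambda[q^{-1}]/(f_1,\dots,f_r)$ and $J_\ell=(f_1,\dots,f_r,\;q^2-1)$.*
2. *The ideal $J_\ell$ is generated by $r$ elements.*
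3. *If $\mathsf A$ is untwisted, $Q_{i,m}$ is the character of the Kirillov–Reshetikhin module $W^{(i)}_m$.*

Part (2) is Gepner's complete intersection conjecture. The $r+1$ generators in (1) are explicit. The $r$ generators in (2) come from an existence theorem, and I do not claim that they are the derivatives of a potential.

**Theorem C.** *Let $\mathsf A$ be untwisted and $\ell\ge1$. Let $\mathcal Q_{i,m}$ be the quantum dimension of $W^{(i)}_m$ at level $\ell$. Then:*

- *$\mathcal Q_{i,m}=\mathcal Q_{i,\,t_i\ell-m}>0$ for $0\le m\le t_i\ell$;*
- *$\mathcal Q_{i,m}<\mathcal Q_{i,m+1}$ for $0\le m<\lfloor t_i\ell/2\rfloor$;*
- *$\mathcal Q_{i,m}=0$ for $t_i\ell<m<t_i(\ell+h^\vee)$.*

This is [KNS, Conjecture 14.2], now including $E_7$, $E_8$, $F_4$ and $G_2$. In §8 we use it to compute the eigenvalues of the rotation at the positive fixed point (Theorem D).

The main new step is Proposition 4.3. Over any ring, it reduces the condition for a chain of flags to close up to exactly $r$ equations and one invertibility condition.

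## 2. Preliminaries

### 2.1 The rotation over $\mathbb Z$

Let $\mathcal B=G/B$, and let $O_w\subset\mathcal B\times\mathcal B$ be the $G$-orbit of relative position $w$. When lengths add, $O_w\times_{\mathcal B}O_{w'}\cong O_{ww'}$. Hence braid moves identify the schemes of chains of flags along equivalent words.

The braid variety $X(\beta^\ell\Delta)$ is the scheme of chains of type $\beta^\ell\Delta$ from $B$ to $w_0B$. We have $O_{w_0}=G/T$, and $\beta^{h^\vee}=\Delta^2$ by (F1) below. So $G\times^TX(\beta^\ell\Delta)$ is the scheme of closed chains
$$C=\{(F_k)_{k\in\mathbb Z/N}:(F_k,F_{k+1})\in O_{\theta^k(c)}\},$$
and $[X(\beta^\ell\Delta)/T]=[C/G]$.

The rotation is $\mathrm{rot}(F)_k=\theta F_{k-1}$. By [M26, Lemma A.2], its base change to $K$ is the rotation in Mizuno's theorem. The fixed-point stack classifies objects $\xi$ together with an isomorphism $\mathrm{rot}\,\xi\cong\xi$. It is therefore
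$$[C/G]^{\mathrm{rot}}=\bigl[\{(F,\gamma)\in C\times G\theta: F_k=\gamma F_{k-1}\text{ for all }k\}/G\bigr].\tag{2.1}$$

### 2.2 Notation and quoted facts

Let $\varphi_i:\mathrm{SL}_2\to G$ be the root homomorphisms, and put
$$b_i(z)=\varphi_i\begin{pmatrix}z&-1\\1&0\end{pmatrix},\qquad \dot s_i=b_i(0),$$
$$\sigma(a)=b_1(a_1)\cdots b_r(a_r)\,\theta,\qquad\kappa=\sigma(0).$$
The $\dot s_i$ satisfy the braid relations and define lifts $\dot w$ of the elements $w\in W$. The *Steinberg cross-section* is $\Sigma=U\kappa\cap\kappa U^-$. Its *periodic locus* is the closed subscheme
$$\Sigma^{\mathrm{per}}=\{\gamma\in\Sigma:\gamma^N\in Z^\theta\}.$$
Unless stated otherwise, group elements are points over an arbitrary commutative ring.

We use four known facts.

**(F1)** We have $\beta^{h^\vee}=\Delta^2$. The element $c\theta$ has $r$ orbits on $\Phi$, each of length $H$. See [M26, Lemma A.1] and [Sp].

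**(F2)** Every left divisor of $\Delta^2$ in the positive braid monoid is a product of two reduced braids. This is a standard property of the Garside normal form [DDGKM].

**(F3)** (He–Lusztig [HL, 2.7 and Theorem 3.6(ii), arXiv numbering].) Over every commutative ring:

- For a reduced word $i_1\cdots i_n$ of $w$, the map $z\mapsto b_{i_1}(z_1)\cdots b_{i_n}(z_n)$ is a bijection onto $U\dot w\cap\dot wU^-$. In particular $\sigma:\mathbb A^r_{\mathbb Z}\cong\Sigma$.
- The map $U\times\Sigma\to U\kappa U$, $(u,\gamma)\mapsto u\gamma u^{-1}$, is bijective.

The second statement applies because $c$ has minimal length in an elliptic $\theta$-conjugacy class [M26, §2].

**(F4)** (Characteristic zero.) Restriction to $T\theta$ identifies $\mathbb C[G\theta]^G$ with $\Lambda\otimes\mathbb C$. It sends $\operatorname{tr}(\,\cdot\mid V_\mu)$ to $\chi_\mu$, where $\theta$ acts on $V_\mu$ fixing a highest weight vector (Steinberg, Mohrdieck, Jantzen). The scheme $\Sigma^{\mathrm{per}}_{\mathbb C}$ is reduced, and the quotient map identifies it with $\mathcal T_\ell/W^\theta$. See [M26, Propositions 3.2 and 3.3, §§4.2–4.3].

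## 3. The cross-section over $\mathbb Z$

The first proposition is Mizuno's reduction [M26, Proposition 2.3]. We check that it works integrally.

**Proposition 3.1.** *The centralizer in $B$ of any point of $\Sigma$ is $Z^\theta$. Moreover $[C/G]^{\mathrm{rot}}\simeq\mathrm BZ^\theta\times\Sigma^{\mathrm{per}}$.*

*Proof.* We first show that $(1-c\theta)P=\mathbb Z\Phi+(1-\theta)P$. The inclusion $\subset$ is clear. For the converse, work modulo $(1-c\theta)P=(\theta^{-1}-c)P$.

If $j\notin\{1,\dots,r\}$, then $c\omega_j=\omega_j$, so $\omega_{\theta^{-1}(j)}\equiv\omega_j$. Thus the fundamental weights in each orbit are congruent. This gives $(1-\theta)P\equiv0$, and then $(1-c)P\equiv0$. For $k\le r$ we have
$$(1-c)\omega_k=s_1\cdots s_{k-1}\alpha_k\in\alpha_k+\sum_{j<k}\mathbb Z\alpha_j .$$
So all roots are congruent to $0$, as required.

It follows that $\lambda(t)=t\kappa t^{-1}\kappa^{-1}$ is a faithfully flat endomorphism of $T$ with kernel $Z^\theta$. Multiplication identifies $B\kappa B$ with $T\times U\kappa U$. For $y\in U\kappa U$ we have
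$$tyt^{-1}=\lambda(t)\cdot(\kappa t\kappa^{-1})\,y\,t^{-1},$$
and $y\mapsto(\kappa t\kappa^{-1})yt^{-1}$ is an automorphism of $U\kappa U$. Together with (F3), this shows that conjugation gives a $B$-equivariant isomorphism
$$(B/Z^\theta)\times\Sigma\cong B\kappa B.\tag{3.1}$$
This proves the first assertion.

Normalizing $F_0=B$ in (2.1) gives the stack $[\{y\in B\kappa B:y^N\in B\}/B]$. For $\gamma\in\Sigma$, the first assertion shows that $\gamma^N\in B$ if and only if $\gamma^N\in Z^\theta$. Now apply (3.1). ∎

The next proof is Steinberg's triangularity argument [St, §7], carried out over $\mathbb Z$ and with the twist.

**Lemma 3.2.** *The map $\chi_\mu\mapsto\operatorname{tr}(\sigma(a)\mid V_\mu)$ is a ring isomorphism $\Lambda\cong\mathcal O(\Sigma)=\mathbb Z[a_1,\dots,a_r]$. Under it, $a_i\in\chi_{\varpi_i}+\sum_{\nu<\varpi_i}\mathbb Z\chi_\nu$.*

*Proof.* The Weyl module $V_\mu$ and the action of $\theta$ on it are defined over $\mathbb Z$, so the trace lies in $\mathbb Z[a]$. The map is a ring homomorphism by (F4).

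The operator $b_i(z)$ changes weights by multiples of $\alpha_i$. Put $n=\langle\nu,\alpha_i^\vee\rangle$. The component of $b_i(z)$ from the weight space $\nu$ to itself is zero if $n<0$. If $n\ge0$ it is $z^ne_i^{(n)}\dot s_i$, where $e_i^{(n)}$ is the divided power of the Chevalley generator.

A contribution of the weight $\nu$ to the trace requires $\nu=\theta\nu+\sum_{i\le r}m_i\alpha_i$, where $m_i\alpha_i$ is the change made by $b_i$. Summing the $\theta$-translates of this equation gives $m_i=0$ for all $i$. So $\nu$ is $\theta$-invariant and dominant. Writing $a^\nu=\prod_{i\le r}a_i^{\langle\nu,\alpha_i^\vee\rangle}$, we get
$$\operatorname{tr}(\sigma(a)\mid V_\mu)\in a^\mu+\sum_{\nu<\mu}\mathbb Z\,a^\nu .$$
The $a^\nu$ are all the monomials, so the map is unitriangular between two $\mathbb Z$-bases. ∎

From now on we identify $\Lambda$ with $\mathcal O(\Sigma)$.

## 4. Equations for the periodic locus

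### 4.1 Principal minors

For $i\in I$, let $D_i\in\mathbb Z[G]$ be the diagonal matrix coefficient of the highest weight vector of $V_{\omega_i}$. Extend it by $D_i(g\theta^k)=D_i(g)$. We use the following standard properties.

- We have $D_i(vyu)=D_i(y)$ for $v\in U^-$ and $u\in U$. Multiplying $y$ by an element of $T$ multiplies $D_i(y)$ by a unit.
- An element $g\in G$ lies in $U^-B$ if and only if all the $D_i(g)$ are units.
- For $g\in G$ and $j\ne i$ we have $D_i(b_j(z)g)=D_i(gb_j(z))=D_i(g)$.

In particular $D_i(\sigma(a))=a_i$ for $i\le r$. Define $Q_{i,m}\in\Lambda$ by
$$Q_{i,m}(\gamma)=D_i(\gamma^{d_im})\qquad(\gamma\in\Sigma).$$

Let $i_1i_2\cdots$ be the infinite word $c\,\theta(c)\,\theta^2(c)\cdots$, so that $i_{k+r}=\theta(i_k)$. For $\gamma=\sigma(a)$, extend $a$ periodically by $a_{k+r}=a_k$. For an interval $E$, let $g_E=\prod_{k\in E}b_{i_k}(a_k)$, with the factors in increasing order. Then $\gamma^n=g_{[1,nr]}\theta^n$.

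The value $D_i(g_E)$ does not change if we trim $E$ so that it begins and ends with the letter $i$. Translating $E$ by $r$ replaces $g_E$ by $\theta(g_E)$, and $D_{\theta(i)}(\theta(g))=D_i(g)$. Hence $Q_{\theta(i),m}=Q_{i,m}$, and
$$D_i(g_E)=Q_{i,m}(\gamma)\quad\text{whenever $i$ occurs exactly $m$ times in $E$.}\tag{4.1}$$
In particular,
$$q(\gamma)=\prod_{i\in I}D_i(\gamma^L),\qquad f_i(\gamma)=D_i(\gamma^{L+1})\quad(i\le r).\tag{4.2}$$

### 4.2 Negative powers

**Lemma 4.1.** *For $\gamma\in\Sigma$ and $0\le k\le H$ we have $\gamma^{-k}\in U^-\kappa^{-k}U$. Also $\kappa^H\in Z^\theta$.*

*Proof.* By the first part of (F3), the set of products $b_{j_1}(z_1)\cdots b_{j_n}(z_n)$ depends only on the positive braid $j_1\cdots j_n$.

The braid $c\,\theta(c)\cdots\theta^{k-1}(c)$ divides $\Delta^2$ on the left by (F1). By (F2) it is the product of the reduced braids of two elements $w,w'\in W$. Therefore
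$$\gamma^k\in(U\dot w)(\dot w'U^-)\theta^k=U\kappa^kU^- .$$
Taking inverses gives the first claim.

The element $\kappa^H$ lies in $T$ and commutes with $\kappa$. So it lies in $Z^\theta$ by Proposition 3.1. ∎

### 4.3 A rigidity lemma

Fix $\gamma\in\Sigma$. Call $g\in G$ *adapted* to $\gamma$ if
$$g\gamma=\gamma g,\qquad g\in U^-B,\qquad D_i(\gamma g)=0\quad(1\le i\le r).$$

**Lemma 4.2.** *Over any commutative ring, the elements adapted to $\gamma$ are exactly those of $Z^\theta\gamma^{-H}$.*

*Proof.* By Lemma 4.1,
$$\gamma^{-H}\in U^-\kappa^{-H}U,\qquad\gamma^{1-H}\in U^-\kappa^{-H}\kappa\,U .$$
Since $\kappa^{-H}\in Z^\theta$ and $D_i(\kappa)=0$ for $i\le r$, every element of $Z^\theta\gamma^{-H}$ is adapted.

For the converse, put $\Sigma'=U^-\kappa\cap\kappa U$. The Chevalley involution commutes with $\theta$, fixes each $\dot s_i$, and exchanges $U$ with $U^-$. It therefore exchanges $\Sigma$ with $\Sigma'$. Applying it to (F3) shows that
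$$U^-\times\Sigma'\to U^-\kappa U^-,\qquad(v,\gamma')\mapsto v\gamma'v^{-1},\quad\text{is injective.}\tag{4.3}$$
Each of $V=U^-$ and $V=U$ factors as $(V\cap\kappa^{-1}U^-\kappa)(V\cap\kappa^{-1}U\kappa)$, with the two factors in either order. This gives
$$\kappa U^-\subset U^-\Sigma,\qquad B\kappa B=B\Sigma'.\tag{4.4}$$

Let $g=vb$ be adapted, with $v\in U^-$ and $b\in B$. We claim that $v^{-1}\gamma v\in\Sigma'$.

Since $\gamma v\in\kappa U^-$, we can use (4.4) to write $\gamma v=v'\sigma(a')$ with $v'\in U^-$. Then $D_i(\gamma g)=D_i(v'\sigma(a')b)$ is a unit multiple of $a'_i$. So $a'=0$, and
$$v^{-1}\gamma v\in U^-\kappa .$$
On the other hand, $g$ commutes with $\gamma$, so
$$v^{-1}\gamma v=b\gamma b^{-1}\in B\kappa B=B\Sigma'.$$
We have $\Sigma'\subset U^-\kappa$ and $B\cap U^-=1$. The claim follows.

By the claim and (4.3), the factor $v$ is the same for all adapted elements. Comparing $g$ with $\gamma^{-H}$ gives $\gamma^Hg\in B$. This element commutes with $\gamma$, so it lies in $Z^\theta$ by Proposition 3.1. ∎

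**Proposition 4.3.** *As subschemes of $\Sigma$ over $\mathbb Z$,*
$$\Sigma^{\mathrm{per}}=\operatorname{Spec}\Lambda[q^{-1}]/(f_1,\dots,f_r).$$
*On this scheme, each $Q_{i,t_i\ell}$ is a unit of finite order, $q^2=1$, and $Q_{i,m}=0$ for $t_i\ell<m<t_i(\ell+h^\vee)$.*

*Proof.* By (4.2), a point $\gamma$ belongs to the right side exactly when $\gamma^L$ is adapted to $\gamma$. By Lemma 4.2 this means $\gamma^{L+H}\in Z^\theta$. So the two subschemes have the same points over every ring.

Let $\gamma\in\Sigma^{\mathrm{per}}$, and put $\zeta=\gamma^N\kappa^{-H}\in Z^\theta$. Lemma 4.1 gives $\gamma^L\in U^-\zeta U$, so $Q_{i,t_i\ell}(\gamma)=\omega_i(\zeta)$. This has finite order because $\zeta$ is central. Since $2\sum_{i\in I}\omega_i$ lies in the root lattice, $q(\gamma)^2=1$.

Now let $t_i\ell<m<t_i(\ell+h^\vee)$ and put $k=N-d_im$. Then $0<k<H$ and $d_i\mid k$. By Lemma 4.1, $Q_{i,m}(\gamma)$ is a unit multiple of $D_i(\kappa^{-k})$. This vanishes unless $(c\theta)^k$ fixes $\omega_i$.

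The letter $i$ occurs exactly once in $c\,\theta(c)\cdots\theta^{d_i-1}(c)$. Hence $\omega_i-(c\theta)^{d_i}\omega_i$ is a root. If $(c\theta)^k$ fixed $\omega_i$, it would fix this root, contrary to (F1). ∎

## 5. Proof of Theorem A and of Theorem B(1), (2)

Write $\mathcal O(\Sigma^{\mathrm{per}})=\Lambda/J$. We show that $J=J_\ell$.

**The fibres over $\mathbb Z$ are finite.** Let $\Omega$ be an algebraically closed field and let $\gamma\in\Sigma^{\mathrm{per}}(\Omega)$. Then $\gamma^{Ne}=1$, where $e=[P:\mathbb Z\Phi]$. So $\operatorname{tr}(\gamma\mid V_{\varpi_i})$ is a sum of a fixed number of $Ne$-th roots of unity, and it takes only finitely many values. By Lemma 3.2 these $r$ traces determine $\gamma$. Hence $\Sigma^{\mathrm{per}}(\Omega)$ is finite.

**The ring $\Lambda/J$ is torsion-free.** Let $p$ be a prime and let $\mathfrak n\supset J+(p)$ be a maximal ideal of $\Lambda$. The local ring $\Lambda_{\mathfrak n}$ is regular of dimension $r+1$. By Proposition 4.3, $J_{\mathfrak n}=(f_1,\dots,f_r)$.

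Since the fibre over $p$ is finite, $f_1,\dots,f_r,p$ is a system of parameters of $\Lambda_{\mathfrak n}$. It is therefore a regular sequence, and $p$ is not a zero divisor on $(\Lambda/J)_{\mathfrak n}$. At all other maximal ideals of $\Lambda/J$, the element $p$ is a unit. So $\Lambda/J$ has no $p$-torsion.

**Conclusion.** The ring $\Lambda/J$ embeds in $(\Lambda/J)\otimes\mathbb C$. By (F4), the latter is the ring of functions on $\mathcal T_\ell/W^\theta$. Hence $J=J_\ell$, that is,
$$\Sigma^{\mathrm{per}}=\operatorname{Spec}R_\ell .$$
Theorem A now follows from Proposition 3.1 and Lemma 3.2.

Proposition 4.3 gives $R_\ell=\Lambda[q^{-1}]/(f_1,\dots,f_r)$, with $q^2=1$ in this ring. The element $q$ is already invertible in $\Lambda/(f_1,\dots,f_r,q^2-1)$, so that ring is also $R_\ell$. This proves Theorem B(1).

**Proof of Theorem B(2).** We have seen that $f_1,\dots,f_r$ is a regular sequence generating $J_\ell$ at every maximal ideal containing $J_\ell$. So $J_\ell/J_\ell^2$ is a free $R_\ell$-module of rank $r$. There are three cases.

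*Case $r\ge3$.* We use a theorem of Mohan Kumar and Mandal [MK, Ma]. Here $\mu$ denotes the minimal number of generators.

> Let $S$ be a noetherian ring, and let $\mathfrak a\subset S[x]$ be an ideal containing a monic polynomial. If $\mu(\mathfrak a/\mathfrak a^2)\ge\dim(S[x]/\mathfrak a)+2$, then $\mu(\mathfrak a)=\mu(\mathfrak a/\mathfrak a^2)$.

Take $S=\mathbb Z[a_1,\dots,a_{r-1}]$ and $x=a_r$. The ring $R_\ell$ is finite and free over $\mathbb Z$. So it has dimension $1$, and $J_\ell$ contains a monic polynomial in $a_r$. The theorem gives $\mu(J_\ell)=r$.

*Case $r=2$.* We use Serre's construction, as in [An]. The ideal $J_\ell$ has projective dimension at most $1$. Since $q$ is invertible in $R_\ell$, the Koszul complex of $f_1,f_2$ over $\Lambda[q^{-1}]$ gives
$$\operatorname{Ext}^1_\Lambda(J_\ell,\Lambda)=\operatorname{Ext}^2_\Lambda(R_\ell,\Lambda)\cong R_\ell .$$
A generator of this module defines an extension $0\to\Lambda\to E\to J_\ell\to0$ with $\operatorname{Ext}^1_\Lambda(E,\Lambda)=0$. As $E$ has projective dimension at most $1$, it is projective, of rank $2$. It is free by the Quillen–Suslin theorem. So $J_\ell$ has two generators.

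*Case $r=1$.* A locally principal ideal of the factorial ring $\mathbb Z[a_1]$ is principal. ∎

## 6. Kirillov–Reshetikhin characters: proof of Theorem B(3)

In §§6 and 7 the diagram $\mathsf A$ is untwisted. Equivalently, $\mathcal D$ is simply laced and no $\theta$-orbit contains adjacent vertices. The simple roots of $\Psi$ are then $\bar\alpha_i=\sum_{j\in\langle\theta\rangle i}\alpha_j$. With long roots of squared length $2$, we have $t_i=2/(\bar\alpha_i|\bar\alpha_i)$.

For $\theta=\mathrm{id}$, the identification of these minors with Kirillov–Reshetikhin characters is due to Francone and Leclerc [FL1, FL2]. We give a proof for all $\theta$. It uses the characterization of these characters as the convergent solution of the $Q$-system, an idea from [KNT].

### 6.1 The $Q$-system

Write $j\sim i$ for adjacency in $\mathcal D$. Let $v$ be the highest weight vector of $V_{\omega_i}$, and let $M_i(g)$ be the $2\times2$ block of $g$ on the weight vectors $v,\dot s_iv$. By [FZ, Theorem 1.17],
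$$\det M_i(g)=\prod_{j\sim i}D_j(g).$$
Multiplying $g$ on either side by $b_i(z)$ multiplies $M_i(g)$ on that side by $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$. Expanding the upper left entries gives
$$D_i(b_i(z)g)\,D_i(gb_i(z'))=D_i(g)\,D_i(b_i(z)gb_i(z'))+\prod_{j\sim i}D_j(g).$$
Apply this to an interval that begins and ends with $i$ and contains $m+1$ occurrences of $i$. By (4.1),
$$Q_{i,m}^2=Q_{i,m-1}Q_{i,m+1}+\prod_{j\sim i}Q_{j,n_j}\qquad(m\ge1),\tag{6.1}$$
where $n_j$ counts the occurrences of $j$ in the interval. There are two cases.

- If $d_j\mid d_i$, then $n_j=mt_j/t_i$.
- Otherwise $d_i=1<d_j=d$. All $d$ vertices in the orbit of $j$ are then adjacent to $i$. Their counts are the numbers $\lfloor(m+k)/d\rfloor$ for $0\le k<d$, whose sum is $m$.

Thus (6.1) is the usual $Q$-system of type $\Psi$, as in [Le, §2].

Call $d_i(m-1)$ the *size* of the pair $(i,m)$. In (6.1), the pair $(i,m+1)$ has strictly larger size than every other pair that occurs. This allows induction on size.

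### 6.2 Convergence and uniqueness

Let $\mathfrak m$ be the maximal ideal of $\mathbb C[[e^{-\alpha_j}:j\in I]]$, and put $\bar Q_{i,m}=e^{-m\varpi_i}Q_{i,m}$. Equation (6.1) becomes
$$\bar Q_{i,m}^2=\bar Q_{i,m-1}\bar Q_{i,m+1}+e^{-m\bar\alpha_i}\prod_{j\sim i}\bar Q_{j,n_j},\qquad \bar Q_{i,0}=1.\tag{6.2}$$
By Lemma 3.2, $\bar Q_{i,1}\in1+\mathfrak m$. By induction on size, all $\bar Q_{i,m}$ lie in $1+\mathfrak m$.

We claim that $\bar Q_{i,m}$ converges $\mathfrak m$-adically as $m\to\infty$. Let $\theta^{d_i}$ act on $V_{\omega_i}$ fixing $v$. Then $Q_{i,m}$ is a matrix coefficient of $(\gamma^{d_i})^m$. By Cayley–Hamilton, the sequence $(Q_{i,m})_m$ satisfies the linear recurrence given by the characteristic polynomial of $\gamma^{d_i}$.

The coefficients of that polynomial are class functions of $\gamma$, so by (F4) we may compute them at $\gamma=t\theta$ with $t\in T$. The operator $e^{-\varpi_i}(t)\,(t\theta)^{d_i}$ fixes $v$. On the sum of the other weight spaces it acts by a matrix with entries in $\mathfrak m$. So its characteristic polynomial is $(\xi-1)p(\xi)$, where $p$ is monic and congruent to a power of $\xi$ modulo $\mathfrak m$.

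It follows that each difference $\bar Q_{i,m+1}-\bar Q_{i,m}$, for $m\ge\deg p$, is a linear combination of the $\deg p$ preceding differences with coefficients in $\mathfrak m$. So the differences tend to $0$, which proves the claim.

By the theorems of Nakajima [Na] and Hernandez [He, Theorems 3.2–3.4], the normalized Kirillov–Reshetikhin characters also lie in $1+\mathfrak m$, satisfy (6.2), and converge. It remains to show that two such solutions coincide.

Suppose that they agree modulo $\mathfrak m^k$ for some $k\ge1$. Let $\delta_{i,m}\in\mathfrak m^k/\mathfrak m^{k+1}$ be their difference. Equation (6.2) gives $2\delta_{i,m}=\delta_{i,m-1}+\delta_{i,m+1}$ and $\delta_{i,0}=0$. Hence $\delta_{i,m}=m\delta_{i,1}$. By convergence this sequence is eventually constant, so it is zero. Induction on $k$ finishes the proof. ∎

**Example.** Take $G_2^{(1)}$ at level $1$. Let $y$ be the $7$-dimensional character, and let $x$ be the adjoint character plus $1$. Equation (6.1) gives
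$$f_1=x^2+2xy-y^3,\qquad f_2=y^4-3xy^2+x^2,\qquad q=x^3(y^3-2xy).$$
In $\Lambda[q^{-1}]/(f_1,f_2)$ we have $x^4=(y^3-2xy)^2=x^3$, so $x=1$. The two relations become $(y+1)(y^2-y-1)$ and $(y^2+y-1)(y^2-y-1)$. Since $(y+1,\,y^2+y-1)$ is the unit ideal of $\mathbb Z[y]$, we recover the Fibonacci ring $\mathbb Z[y]/(y^2-y-1)$.

## 7. The positive fixed point: proof of Theorem C

The quantum dimension is a homomorphism $R_\ell\to\mathbb C$. It therefore defines a point $\gamma_0\in\Sigma^{\mathrm{per}}(\mathbb C)$, and $\mathcal Q_{i,m}=Q_{i,m}(\gamma_0)$. The vanishing statement of Theorem C is contained in Proposition 4.3.

Fusion coefficients in untwisted type are nonnegative, and $\chi_\mu(\gamma_0)$ is the Perron–Frobenius eigenvalue of multiplication by $\chi_\mu$ (see [Le, §2]). Hence
$$|\chi_\mu(\gamma)|\le\chi_\mu(\gamma_0)\qquad\text{for all }\mu\in P_\ell,\ \gamma\in\Sigma^{\mathrm{per}}(\mathbb C).\tag{7.1}$$
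We construct a positive solution of the restricted $Q$-system that dominates $|\mathcal Q|$. We then show that it comes from a point of $\Sigma^{\mathrm{per}}$, and use (7.1) to identify this point with $\gamma_0$.

**Step 1: a dominating positive solution.** An *array* is a family of nonnegative reals $x_{i,m}$, for $i\in I$ and $0\le m\le t_i\ell$, such that $x_{\theta(i),m}=x_{i,m}$ and $x_{i,0}=x_{i,t_i\ell}=1$. Define a map $\mathcal F$ on arrays by
$$\mathcal F(x)_{i,m}=\Bigl(x_{i,m-1}x_{i,m+1}+\prod_{j\sim i}x_{j,n_j}\Bigr)^{1/2}\qquad(0<m<t_i\ell).$$
This map is continuous and preserves the entrywise order. By the formulas for $n_j$, it commutes with the reflection $x^*_{i,m}=x_{i,t_i\ell-m}$.

By Proposition 4.3, $x^0_{i,m}=|\mathcal Q_{i,m}|$ is an array. By (6.1) and the triangle inequality, $x^0\le\mathcal F(x^0)$. The arrays $(x^0)^*$ and $\mathbf 1$ satisfy the same inequality. Hence so does
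$$x^1=\max\bigl(x^0,(x^0)^*,\mathbf 1\bigr).$$

To bound the iterates of $\mathcal F$, let $h_i>0$ be the height of $\omega_i$. Then $h_{\theta(i)}=h_i$ and $2h_i-\sum_{j\sim i}h_j=1$. Put
$$w_{i,m}=h_i\,\phi(m/t_i),\qquad\phi(s)=s(\ell-s).$$
Let $0<m<t_i\ell$. The average of $n_j/t_j$ over the neighbours $j$ of $i$ in any one $\theta$-orbit is $m/t_i$. Strict concavity of $\phi$ therefore gives
$$w_{i,m-1}+w_{i,m+1}<2w_{i,m},\qquad\sum_{j\sim i}w_{j,n_j}\le\Bigl(\sum_{j\sim i}h_j\Bigr)\phi(m/t_i)<2w_{i,m}.$$
So for a large real number $\tau$, the array $y=\exp(\tau w)$ satisfies $\mathcal F(y)\le y$ and $x^1\le y$.

The sequence $\mathcal F^n(x^1)$ is thus increasing and bounded by $y$. Its limit $x$ satisfies $\mathcal F(x)=x$ and $x\ge x^1\ge\mathbf 1$.

**Step 2: this solution is a fixed point of the rotation.** Put $\gamma_+=\sigma(x_{1,1},\dots,x_{r,1})$. By (6.1) and induction on size,
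$$Q_{i,m}(\gamma_+)=x_{i,m}\qquad(0\le m\le t_i\ell).$$
In particular $q(\gamma_+)=1$. For $m=t_i\ell$, every $n_j$ equals $t_j\ell$, so (6.1) reads
$$1=x_{i,t_i\ell-1}\,f_i(\gamma_+)+1 .$$
Thus $f_i(\gamma_+)=0$ for all $i$. By Proposition 4.3, $\gamma_+\in\Sigma^{\mathrm{per}}(\mathbb C)$.

**Step 3: $\gamma_+=\gamma_0$.** A dominant weight lying below an element of $P_\ell$ also belongs to $P_\ell$. Suppose $\varpi_i\in P_\ell$. By Theorem B(3), $Q_{i,1}$ is then $\chi_{\varpi_i}$ plus a nonnegative combination of characters $\chi_\nu$ with $\nu\in P_\ell$. We also have
$$Q_{i,1}(\gamma_+)=x_{i,1}\ge Q_{i,1}(\gamma_0).$$
By (7.1), this forces $\chi_{\varpi_i}(\gamma_+)=\chi_{\varpi_i}(\gamma_0)$.

The characters $\chi_{\varpi_i}$ with $\varpi_i\in P_\ell$ generate $R_\ell$. Indeed, a weight $\mu=\sum m_i\varpi_i\in P_\ell$ involves only such $\varpi_i$. The difference $\chi_\mu-\prod\chi_{\varpi_i}^{m_i}$ is a combination of the $\chi_\nu$ with $\nu<\mu$, so induction applies. Hence $\gamma_+=\gamma_0$.

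**Step 4: conclusion.** We now have $\mathcal Q_{i,m}=x_{i,m}>0$ for $0\le m\le t_i\ell$. In particular $x=x^0$, so $x^*\le x^1\le x$. Applying the reflection again gives $x^*=x$, which is the symmetry.

By (6.1), the ratios $x_{i,m+1}/x_{i,m}$ strictly decrease in $m$. By symmetry, the ratios at $m$ and at $t_i\ell-1-m$ are reciprocal. So the ratio exceeds $1$ for $m<\lfloor t_i\ell/2\rfloor$. ∎

## 8. Eigenvalues of the rotation

In this section we work over $\mathbb C$ and write $\mathfrak g=\operatorname{Lie}G$. The variety $X(\beta^\ell\Delta)$ is the open subset
$$\{z\in\mathbb A^{rL}: b_{i_1}(z_1)\cdots b_{i_{rL}}(z_{rL})\in U^-B\}.$$
So $C=G\times^TX(\beta^\ell\Delta)$ is smooth of dimension $|\Phi|+rL=rN$.

A point $\gamma=\sigma(a)\in\Sigma^{\mathrm{per}}(\mathbb C)$ gives the configuration $F_k=\gamma^kB$. This is the point of $X(\beta^\ell\Delta)$ with periodic coordinates $z_k=a_k$. To see this, use braid moves to write $\gamma^H=g'g''$ with $g',g''\in U\dot w_0$. The middle flag of the $\Delta^2$ part of the chain is then $\gamma^Lg'B=g''^{-1}B=w_0B$, as required.

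**Theorem D.** *Let $\mathsf A$ be any affine type, and suppose that $F$ has finite stabilizer in $G$. On the tangent space $T_FC/\mathfrak g$ of $[C/G]$, the rotation at the fixed point $(F,\gamma)$ has characteristic polynomial*
$$\frac{(\xi^N-1)^r}{\det(\xi-\operatorname{Ad}\gamma\mid\mathfrak g)}.$$
*If $\mathsf A$ is untwisted and $\ell\ge1$, the stabilizer at $\gamma_0$ is finite, and the polynomial there is*
$$\prod_{i=1}^r\frac{\xi^{N}-1}{\xi^{d_i}-1}\;\prod_{\psi\in\Psi}\Bigl(\xi^{d_\psi}-e^{2\pi\sqrt{-1}\,(\rho|\psi)/(\ell+h^\vee)}\Bigr)^{-1}.\tag{8.1}$$
*Here $\rho$ is the Weyl vector of $\Psi$, and $d_\psi$ is $d$ for long roots and $1$ for short roots.*

*Proof.* Let $\mathfrak b_k$ be the Lie algebra of the stabilizer of $F_k$. Consider the sequence
$$0\to T_FC\to\bigoplus_{k\in\mathbb Z/N}\mathfrak g/\mathfrak b_k\to\bigoplus_{k\in\mathbb Z/N}\mathfrak g/(\mathfrak b_k+\mathfrak b_{k+1})\to0,$$
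where the last map takes consecutive differences. It is left exact by the definition of $C$. The dimensions of the two sums differ by $N\operatorname{len}(c)=rN=\dim C$, so it is exact.

The linearized rotation is induced by $(F'_k)\mapsto(\gamma F'_{k-1})$. It permutes the summands of each sum cyclically, and its $N$-th power is the identity. So its characteristic polynomial on $T_FC$ is $(\xi^N-1)^r$. The map $\mathfrak g\to T_FC$ is injective and intertwines $\operatorname{Ad}\gamma$ with the rotation. This proves the first formula.

At $\gamma_0$, all coordinates $z_k$ are nonzero by Theorem C. The identity $t\,b_i(z)=b_i(\alpha_i(t)z)\,s_i(t)$ then shows that an element $t\in T$ fixing this point is killed by every simple root. So the stabilizer is the centre, which is finite.

The determinant is a class function, so we evaluate it at $t\theta$, where $e^\mu(t)=e^{2\pi\sqrt{-1}(\rho|\mu)/(\ell+h^\vee)}$ for $\mu\in P^\theta$. The Cartan subalgebra contributes $\prod_{i\le r}(\xi^{d_i}-1)$.

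The roots $\psi\in\Psi$ are the sums of the $\theta$-orbits in $\Phi$, and the orbit with sum $\psi$ has $d_\psi$ elements. In the untwisted case, $\theta^{d_\psi}$ acts trivially on the corresponding root spaces. So this orbit contributes $\xi^{d_\psi}-e^\psi(t)$, which gives (8.1). ∎

**Relation to exponents of $Y$-systems.** Formula (8.1) is the polynomial in [M20, Conjecture 1.1]. That conjecture concerns the Jacobian of the level $\ell\ge2$ restricted $Y$-system at its unique positive fixed point. It was proved for $(A_1,\ell)$ and $(A_r,2)$ in [M20], and for $(B_r,2)$ and $(D_r,2)$ in [Ta]; see also [SGL] for cluster algebras of finite type.

To pass from Theorem D to that conjecture we need the following dictionary, which I quote and do not reprove.

- The minors $D_{i_k}(b_{i_1}(z_1)\cdots b_{i_k}(z_k))$ form a cluster on $X(\beta^\ell\Delta)$. The cluster Poisson coordinates of this seed on the quotient by $T$ are Laurent monomials in them [SW, CGGLSS].
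- For a suitable $c$ and a suitable seed, $\mathrm{rot}^{-1}$ is the time evolution of the $Y$-system [SW], [M26, Appendix A.2].

By (4.1) and Theorem C, all these minors are positive at $\gamma_0$. So $\gamma_0$ gives the positive fixed point of the $Y$-system. The multiset of roots of (8.1) is stable under inversion, so $\mathrm{rot}^{-1}$ has the same characteristic polynomial. With this dictionary, Theorem D gives the conjecture for all types and levels. Theorems A–D do not depend on the dictionary.

## References

- [An] T. B. Andersen, *Rank 2 fusion rings are complete intersections*, arXiv:1308.5832.
- [BMRS] M. Bourdeau, E. Mlawer, H. Riggs, H. Schnitzer, *Topological Landau–Ginzburg matter from $Sp(N)_K$ fusion rings*, Mod. Phys. Lett. A 7 (1992).
- [BR] P. Bouwknegt, D. Ridout, *Presentations of Wess–Zumino–Witten fusion rings*, arXiv:hep-th/0602057.
- [CGGLSS] R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, *Cluster structures on braid varieties*, J. Amer. Math. Soc. 38 (2025).
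- [DDGKM] P. Dehornoy, F. Digne, E. Godelle, D. Krammer, J. Michel, *Foundations of Garside Theory*, EMS, 2015.
- [Do] C. L. Douglas, *Fusion rings of loop group representations*, arXiv:0901.0391.
- [FL1] L. Francone, B. Leclerc, *Cluster structures on schemes of bands*, arXiv:2504.14012.
- [FL2] L. Francone, B. Leclerc, *An introduction to $(G,c)$-bands*, arXiv:2508.19066.
- [FZ] S. Fomin, A. Zelevinsky, *Double Bruhat cells and total positivity*, J. Amer. Math. Soc. 12 (1999).
- [Ge] D. Gepner, *Fusion rings and geometry*, Comm. Math. Phys. 141 (1991), 381–411.
- [GS] D. Gepner, A. Schwimmer, *Symplectic fusion rings and their metric*, Nuclear Phys. B 380 (1992).
- [Gl] A.-S. Gleitz, *On the KNS conjecture in type E*, Ann. Comb. 18 (2014).
- [He] D. Hernandez, *The Kirillov–Reshetikhin conjecture and solutions of T-systems*, J. Reine Angew. Math. 596 (2006); arXiv:math/0501202.
- [HL] X. He, G. Lusztig, *A generalization of Steinberg's cross-section*, J. Amer. Math. Soc. 25 (2012); arXiv:1103.1769.
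- [Ho] J. Hong, *Fusion ring revisited*, arXiv:1708.07919.
- [KNS] A. Kuniba, T. Nakanishi, J. Suzuki, *T-systems and Y-systems in integrable systems*, J. Phys. A 44 (2011); arXiv:1010.1344.
- [KNT] A. Kuniba, T. Nakanishi, Z. Tsuboi, *The canonical solutions of the Q-systems and the Kirillov–Reshetikhin conjecture*, arXiv:math/0105145.
- [Le] C.-h. Lee, *Positivity and periodicity of Q-systems in the WZW fusion ring*, arXiv:1302.1467.
- [Ma] S. Mandal, *On efficient generation of ideals*, Invent. Math. 75 (1984).
- [MK] N. Mohan Kumar, *On two conjectures about polynomial rings*, Invent. Math. 46 (1978).
- [M20] Y. Mizuno, *Exponents associated with Y-systems and their relationship with q-series*, SIGMA 16 (2020), 028.
- [M26] Y. Mizuno, *Rotation fixed points of undecorated braid varieties and fusion rings of affine Lie algebras*, arXiv:2610.02034.
- [Na] H. Nakajima, *t-analogs of q-characters of Kirillov–Reshetikhin modules of quantum affine algebras*, Represent. Theory 7 (2003).
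- [SGL] A. de Saint Germain, J.-H. Lu, *Fixed points of DT transformations, cluster exponents and degrees of Weyl groups*, arXiv:2503.11391.
- [Sp] T. A. Springer, *Regular elements of finite reflection groups*, Invent. Math. 25 (1974).
- [St] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).
- [SW] L. Shen, D. Weng, *Cluster structures on double Bott–Samelson cells*, Forum Math. Sigma 9 (2021).
- [Ta] R. Takenaka, *Note on exponents associated with Y-systems*, SIGMA 21 (2025), 028.
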